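\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{tikz}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\ep}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\newcommand{\len}{\operatorname{len}}
\newcommand{\across}{\text{\rm across }}
\newcommand{\around}{\text{\rm around }}
\newcommand{\ExitEv}{\mathsf{Exit}}
\newcommand{\LoopEv}{\mathsf{Loop}}

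\title{A short proof of the uniqueness of the Liouville quantum gravity metric in all phases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof that for every $\xi>0$ the Liouville quantum gravity metric with parameter $\xi$ is determined by its axioms up to a deterministic factor, and that Liouville first passage percolation converges to it. This covers every matter central charge in $(-\infty,25)$. The result is due to Gwynne and Miller in the subcritical phase and to Ding and Gwynne in general.

The proof looks at one geodesic near one uniformly sampled point. A first moment estimate, obtained by subtracting a single bump function from the field, shows that any two candidate metrics are ordered. We need no confluence or uniqueness of geodesics, no counting argument, and no quantitative information about optimal bi-Lipschitz constants.
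\end{abstract}

\tableofcontents

\section{Introduction}\label{sec-intro}

\subsection{Overview}\label{sec-overview}

Liouville quantum gravity (LQG), which goes back to Polyakov~\cite{polyakov}, is the random planar geometry in which lengths are formally multiplied by $e^{\xi h}$, where $h$ is a Gaussian free field (GFF) and $\xi>0$. The parameter $\xi$ determines an exponent $Q>0$ and a matter central charge $25-6Q^2$. The model is \emph{subcritical}, \emph{critical} or \emph{supercritical} according as $Q>2$, $Q=2$ or $Q<2$. In the last case the metric has a dense set of \emph{singular points}, which lie at infinite distance from all other points.

The construction of the LQG metric has two halves. The first produces subsequential limits of a regularized metric and checks that they satisfy certain axioms~\cite{dddf,dg-tight,pfeffer}. The second shows that the axioms determine the metric. Gwynne and Miller~\cite{gm-uniqueness} carried out the second half in the subcritical phase, using confluence of geodesics~\cite{gm-confluence}. Ding and Gwynne~\cite{dg-uniqueness} did so for all $\xi>0$, with a counting argument in place of confluence. Each of these two uniqueness papers is over a hundred pages long. Their scheme has since been adapted to other models; see~\cite{dfh,abk} and the discussion in~\cite[Section 1.2]{kkmt}. We know of no later simplification for LQG.

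This paper gives a new proof of the second half, for all $\xi>0$. Theorems~\ref{thm-lfpp}, \ref{thm-strong} and~\ref{thm-weak} below are Theorems 1.3, 1.8 and 1.13 of~\cite{dg-uniqueness}. The proof is shorter for three reasons.
\begin{itemize}
\item The earlier proofs control many geodesics at once by a union bound, so they need each geodesic to behave well with overwhelming probability. This is the purpose of confluence and of the counting argument. We only need a statement about almost every point of one geodesic, and a first moment estimate gives it.
\item The earlier proofs show that the optimal bi-Lipschitz constants between two candidate metrics are nearly attained, with regularity, at many scales~\cite[Section 3]{dg-uniqueness}. We only use that, of two random variables, one is at most the other with probability at least $1/2$.
\item We compare distances between disks rather than between points. A geodesic therefore never has to be steered close to a prescribed point, a step which singular points make delicate~\cite[Sections 5.9 and 5.10]{dg-uniqueness}.
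\end{itemize}

No result of~\cite{dg-uniqueness} is used. Our inputs are the existence of subsequential limits (Proposition~\ref{prop-exist}), two independence lemmas for the GFF (Lemmas~\ref{lem-annuli} and~\ref{lem-disks}), some qualitative properties of the metric (Lemma~\ref{lem-basic}), and bi-Lipschitz equivalence (Lemma~\ref{lem-bilip}). All of them come from papers which precede~\cite{dg-uniqueness} and on which it also relies.

\subsection{Convergence of Liouville first passage percolation}\label{sec-lfpp}

Unless we say otherwise, $h$ is a whole-plane GFF, $h_r(z)$ is its average over the circle of radius $r$ about $z$, and $h_1(0)=0$. Let $h^*_\ep$ be the convolution of $h$ with the kernel $(\pi\ep^2)^{-1}e^{-|z|^2/\ep^2}$. \emph{Liouville first passage percolation} (LFPP) assigns to a piecewise $C^1$ path $P$ the length
\[
\int e^{\xi h^*_\ep(P(t))}|P'(t)|\,dt ,
\]
and $D^\ep_h$ denotes the resulting metric on $\C$. Let $\mathfrak a_\ep$ be the median of the infimal LFPP length of a path in $[0,1]^2$ joining the two vertical sides. By~\cite[Proposition 1.1]{dg-tight} and~\cite{dgs}, there is $Q=Q(\xi)>0$ with $\mathfrak a_\ep=\ep^{1-\xi Q+o(1)}$ as $\ep\to0$.

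Metrics in this paper may take the value $\infty$. Lower semicontinuous functions on $\C\times\C$ carry a metrizable topology (see~\cite[Section 1.2]{dg-tight}) in which $d_n\to d$ means that, for all $u,v\in\C$,
\begin{align}
&\liminf_n d_n(u_n,v_n)\ge d(u,v)\quad\text{for every sequence }(u_n,v_n)\to(u,v), \label{eqn-liminf}\\
&\lim_n d_n(u_n,v_n)= d(u,v)\quad\text{for some sequence }(u_n,v_n)\to(u,v). \label{eqn-recovery}
\end{align}

\begin{thm}\label{thm-lfpp}
Let $\xi>0$ and let $h$ be a whole-plane GFF plus a possibly random bounded continuous function. As $\ep\to0$, the metrics $\mathfrak a_\ep^{-1}D_h^\ep$ converge in probability, in the above topology, to a random metric on $\C$.
\end{thm}

\subsection{Characterization of the LQG metric}\label{sec-strong}

For a metric $d$ on $\C$, write $\len(P;d)$ for the $d$-length of a path $P$. The \emph{internal distance} $d(u,v;U)$ is the infimum of the $d$-lengths of paths from $u$ to $v$ in $U$. Distances between sets are infima over pairs of points.

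\begin{defn}\label{def-strong}
A \emph{(strong) LQG metric with parameter $\xi$} is a measurable map $h\mapsto D_h$ from distributions on $\C$ to lower semicontinuous metrics on $\C$ such that the following hold whenever $h$ is a whole-plane GFF plus a possibly random continuous function.
\begin{enumerate}[I.]
\item \textbf{Length space.} A.s., $D_h(u,v)=D_h(u,v;\C)$ for all $u,v$.
\item \textbf{Locality.} For each deterministic open set $U$, the restriction $h|_U$ a.s.\ determines $D_h(\cdot,\cdot;U)$.
\item \textbf{Weyl scaling.} A.s., for all continuous $f:\C\to\R$ and all $u,v$,
\[
D_{h+f}(u,v)=\inf_P\int_0^{\len(P;D_h)}e^{\xi f(P(t))}\,dt ,
\]
where $P$ ranges over paths from $u$ to $v$ of finite $D_h$-length, run at unit $D_h$-speed.
\item \textbf{Scale and translation covariance.} For each $r>0$ and $z\in\C$, a.s.\ $D_h(r\cdot+z,r\cdot+z)=D_{h(r\cdot+z)+Q\log r}$.
\item \textbf{Finiteness.} If $U$ is a deterministic connected open set and $K_1,K_2\subset U$ are deterministic disjoint connected compact sets, each with more than one point, then a.s.\ $D_h(K_1,K_2;U)<\infty$.
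\end{enumerate}
\end{defn}

\begin{thm}\label{thm-strong}
For each $\xi>0$ there is an LQG metric $D$ with parameter $\xi$ such that the limit in Theorem~\ref{thm-lfpp} is a.s.\ $D_h$. If $\wt D$ is any LQG metric with parameter $\xi$, there is a deterministic $\lambda>0$ such that a.s.\ $\wt D_h=\lambda D_h$ whenever $h$ is a whole-plane GFF plus a continuous function.
\end{thm}

\subsection{Weak LQG metrics}\label{sec-weak}

Exact scale covariance is not known in advance for subsequential limits of LFPP, so one proves uniqueness in a larger class. A \emph{circuit} in an open Euclidean annulus $A$ is a path in $A$ which separates its two boundary circles. Write $d(\around A)$ for the infimal $d$-length of a circuit in $A$, and $d(\across A)$ for the $d$-distance between the boundary circles.

\begin{defn}[\cite{pfeffer,dg-uniqueness}]\label{def-weak}
A \emph{weak LQG metric with parameter $\xi$} is defined as in Definition~\ref{def-strong}, with Axioms IV and V replaced by the following.
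\begin{enumerate}
\item[IV$'$.] \textbf{Translation invariance.} For each $z\in\C$, a.s.\ $D_h(\cdot+z,\cdot+z)=D_{h(\cdot+z)}$.
\item[V$'$.] \textbf{Tightness across scales.} If $h$ is a whole-plane GFF and $A$ is a fixed Euclidean annulus, then the laws of
\[
r^{-\xi Q}e^{-\xi h_r(0)}D_h(\across rA)\quad\text{and}\quad r^{-\xi Q}e^{-\xi h_r(0)}D_h(\around rA),\qquad r>0,
\]
form a tight family on $(0,\infty)$.
\end{enumerate}
\end{defn}

\begin{thm}\label{thm-weak}
If $D$ and $\wt D$ are weak LQG metrics with the same parameter $\xi>0$, there is a deterministic $\lambda>0$ such that a.s.\ $\wt D_h=\lambda D_h$ whenever $h$ is a whole-plane GFF plus a continuous function.
\end{thm}

Sections~\ref{sec-prelim}--\ref{sec-construction} prove Theorem~\ref{thm-weak}. The other two theorems follow from it along the lines of~\cite{gm-uniqueness,dg-uniqueness}, as we now show. We use the following existence result. It is~\cite[Theorem 1.7]{pfeffer}, which builds on~\cite{dg-tight}, with the scaling factor $r^{\xi Q}$ in Axiom V$'$ supplied by~\cite[Theorem 1.9]{dg-compare}.

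\begin{prop}[\cite{pfeffer,dg-tight,dg-compare}]\label{prop-exist}
Every sequence of positive numbers tending to $0$ has a subsequence $(\ep_n)$ for which there is a weak LQG metric $D$ such that $\mathfrak a_{\ep_n}^{-1}D_h^{\ep_n}\to D_h$ in probability whenever $h$ is a whole-plane GFF plus a bounded continuous function.
\end{prop}

The next lemma fixes the multiplicative constant. It plays no part in the proof of Theorem~\ref{thm-weak}. Since crossing lengths are not continuous in our topology, we include a proof in Section~\ref{sec-median}.

\begin{lem}\label{lem-median}
Let $D$ be as in Proposition~\ref{prop-exist} and let $L$ be the infimal $D_h$-length of a path in $[0,1]^2$ joining the two vertical sides. Then $1$ is the unique median of $L$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm-lfpp}, assuming Theorem~\ref{thm-weak}]
Any two metrics given by Proposition~\ref{prop-exist} differ by a deterministic factor, which is $1$ by Lemma~\ref{lem-median}. So every sequence has a subsequence converging in probability to one and the same limit.
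\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-strong}, assuming Theorem~\ref{thm-weak}]
The limit in Theorem~\ref{thm-lfpp} is a weak LQG metric, so it suffices to show that weak and strong LQG metrics are the same thing.

Let $D$ be strong. Axiom IV$'$ is a special case of IV. By III and IV, the law of $r^{-\xi Q}e^{-\xi h_r(0)}D_h(r\cdot,r\cdot)$ does not depend on $r$. So V$'$ only asks that the distances across and around a fixed annulus be positive and finite. They are positive because a lower semicontinuous metric is bounded away from $0$ on compact subsets of $\{(u,v):u\ne v\}$. They are finite by V, since a circuit can be assembled from lengthwise crossings of finitely many thin rectangles.

Now let $D$ be weak. Axiom V holds by Lemma~\ref{lem-basic} below. For $b>0$ put
\[
D^{(b)}_h(u,v):=D_{h(b\cdot)+Q\log b}(u/b,v/b).
\]
This map inherits I--III and IV$'$. With $h':=h(b\cdot)-h_b(0)$, which has the law of $h$, Weyl scaling gives
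\begin{equation}\label{eqn-rescale}
r^{-\xi Q}e^{-\xi h_r(0)}D^{(b)}_h(r\cdot,r\cdot)=(r/b)^{-\xi Q}e^{-\xi h'_{r/b}(0)}D_{h'}\big(\tfrac rb\,\cdot,\tfrac rb\,\cdot\big),
\end{equation}
so it also inherits V$'$. By Theorem~\ref{thm-weak}, $D^{(b)}=\lambda D$ for some $\lambda>0$, and by iteration $D^{(b^j)}=\lambda^jD$ for $j\in\N$. Now apply~\eqref{eqn-rescale} with both $b$ and $r$ replaced by $b^j$. It shows that the law of $\lambda^j b^{-j\xi Q}e^{-\xi h_{b^j}(0)}D_h(\across b^jA)$ does not depend on $j$. By V$'$ we get $\lambda=1$. Together with IV$'$, this is Axiom IV.
\end{proof}

\subsection{Outline}\label{sec-outline}

Since constant multiples of weak LQG metrics are weak LQG metrics, it is enough to show that any two of them are ordered.

\begin{prop}\label{prop-order}
Let $D,\wt D$ be weak LQG metrics with parameter $\xi$ and let $\zeta\in(0,1)$. Then either a.s.\ $\wt D_h\le(1+\zeta)D_h$, or a.s.\ $D_h\le(1+\zeta)\wt D_h$.
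\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm-weak}, assuming Proposition~\ref{prop-order}]
Let $\lambda_-$ be the largest and $\lambda_+$ the smallest deterministic constant such that a.s.\ $\lambda_-D_h\le\wt D_h\le\lambda_+D_h$. By Lemma~\ref{lem-bilip} below, $0<\lambda_-\le\lambda_+<\infty$. Apply the proposition to $\sqrt{\lambda_-\lambda_+}\,D$ and $\wt D$. Either alternative gives $\lambda_+/\lambda_-\le(1+\zeta)^2$, so $\lambda_-=\lambda_+$. Weyl scaling extends the conclusion to a GFF plus a continuous function.
\end{proof}

Call a segment of a $D_h$-geodesic a \emph{shortcut} if the $\wt D_h$-distance between its endpoints is less than $1+\zeta$ times their $D_h$-distance. By the Vitali covering theorem, $\wt D_h\le(1+\zeta)D_h$ will follow once almost every point of a typical geodesic lies in arbitrarily small shortcuts. Section~\ref{sec-prelim} collects the estimates needed to prove this.

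\textbf{Section~\ref{sec-core}: the core argument.} Let $X$ be a uniform point on a geodesic. Suppose that, at a positive fraction of scales, subtracting a bump function near $X$ creates a shortcut there. The Cameron--Martin cost is the same at every scale, so $X$ lies in arbitrarily small shortcuts with probability bounded below. A small bump barely changes any macroscopic observable of $(h,X)$. The same lower bound therefore holds after weighting by any such observable, and this forces the probability to be $1$.

\textbf{Section~\ref{sec-construction}: the bump function.} The bump is supported on a necklace of small disks which nearly touch. Subtracting it effectively contracts each disk to a point, and a geodesic which is attracted to the necklace then hops from each disk to the next. A hop yields a shortcut if the two disks are at least as close for $\wt D_h$ as for $D_h$. After possibly exchanging the two metrics, each horizontal gap has this property with probability at least $1/2$, at half of the scales. Every long stretch of the necklace is then very likely to contain such a gap.

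Several of these ideas have earlier sources. Forcing a geodesic through a shortcut by subtracting a bump function, and planting many candidate shortcuts by long-range independence, come from~\cite{gm-uniqueness}. Using a single ring-shaped configuration, with small circuits controlling where the geodesic enters and leaves it, comes from~\cite[Section 5]{dg-uniqueness}. Local modification arguments in first passage percolation go back to van den Berg and Kesten~\cite{vdbk}; see also~\cite{jacquet}. The field seen from a typical point of an LQG geodesic is studied in~\cite{bbg}. Combining a sampled point with Cameron--Martin shifts is in the spirit of Shamov's characterization of Gaussian multiplicative chaos~\cite{shamov}, and approximation by cylinder functions is the usual route to zero-one laws.

\section{Preliminaries}\label{sec-prelim}

\subsection{Notation}

We write $B_r(z)$ for the open Euclidean disk and $\A_{s,r}(z):=B_r(z)\setminus\ol B_s(z)$, and we omit $z$ when it is $0$. The Lebesgue measure of $S\subset\R$ is $|S|$. A \emph{geodesic from $K_1$ to $K_2$} is a path between these sets whose length equals their distance and is finite. Unless we say otherwise, it is parametrized by $[0,1]$ at constant speed.

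All $\sigma$-algebras are completed. An event is \emph{determined by $h|_U$ modulo constants} if it is measurable with respect to the pairings $(h,\psi)$, where $\psi\in C_c^\infty(U)$ has integral zero. By locality and Weyl scaling, this holds for events defined through ratios of internal distances in $U$. The Dirichlet inner product is $(f,g)_\nabla=\frac1{2\pi}\int\nabla f\cdot\nabla g$.

\subsection{Independence properties of the GFF}

The first lemma is a special case of~\cite[Lemma 3.1]{gm-local}. The second is a rescaled special case of~\cite[Lemma 2.7]{gm-uniqueness}. Both are consequences of the Markov property of the GFF, and neither involves a metric.

\begin{lem}[\cite{gm-local}]\label{lem-annuli}
Given $0<s_1<s_2<1$, $\alpha>0$ and $\beta\in(0,1)$, there are $p\in(0,1)$ and $c>0$ with the following property. Let $y\in\C$, and let $\rho_k>0$ satisfy $\rho_{k+1}\le s_1\rho_k$ for $k\in\N$. Let $E_k$ be an event of probability at least $p$ determined by $h|_{\A_{s_1\rho_k,s_2\rho_k}(y)}$ modulo constants. Then for each $N$, the probability that fewer than $\beta N$ of $E_1,\dots,E_N$ occur is at most $ce^{-\alpha N}$.
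\end{lem}

\begin{lem}[\cite{gm-uniqueness}]\label{lem-disks}
For each $q\in(0,1)$ there is $n_*\in\N$ with the following property. Let $\rho>0$ and let $y_1,\dots,y_{n_*}$ be at pairwise distances at least $4\rho$. If each $E_i$ is determined by $h|_{B_\rho(y_i)}$ modulo constants and has probability at least $1/2$, then $\PP[\bigcup_iE_i]\ge q$.
\end{lem}

Put $r_k:=100^{-k}$ for $k\in\N$. Tile the plane by half-open squares of side $r_k$ with corners in $r_k\Z^2$. Let $Z_k$ be the set of their centers, and let $z_k(x)$ be the center of the square containing $x$. Note that $|z_k(x)-x|<3r_k/4$. We will use Lemma~\ref{lem-annuli} only in the following form.

\begin{lem}\label{lem-scales}
There are universal constants $p_0\in(0,1)$ and $c_0>0$ with the following property. For $k\in\N$ and $z\in Z_k$, let $E_k(z)$ be an event of probability at least $p_0$ determined by $h|_{\A_{r_k,10r_k}(z)}$ modulo constants. Then for $R\ge1$ and $N\in\N$, with probability at least $1-c_0R^22^{-N}$,
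\[
\#\{k\le N: E_k(z_k(x))\text{ occurs}\}\ge 3N/4\quad\text{for all }x\in B_R .
\]
\end{lem}

\begin{proof}
The tilings are nested, so it is enough to consider the $O(R^2100^{2N})$ points $y=z_N(x)$. We have $\A_{r_k,10r_k}(z_k(y))\subset\A_{r_k/4,11r_k}(y)$. Apply Lemma~\ref{lem-annuli} with $\rho_k=25r_k$, $s_1=1/100$, $s_2=1/2$, $\beta=3/4$ and $e^\alpha=2\cdot100^2$, and take a union bound over $y$.
\end{proof}

\subsection{Known facts about weak LQG metrics}

The next lemma collects Propositions 1.8, 1.10, 1.12 and 1.13 of~\cite{pfeffer}. Part (c) is used only in Section~\ref{sec-median}.

\begin{lem}[\cite{pfeffer}]\label{lem-basic}
A weak LQG metric $D$ satisfies Axiom V, and a.s.\ the following hold.
\begin{enumerate}[(a)]
\item The identity map from $(\C,D_h)$ to the Euclidean plane is continuous.
\item Any two points at finite $D_h$-distance are joined by a geodesic.
\item The set $\mathbb Q^2$ is $D_h$-dense in the set of non-singular points. Each non-singular point is surrounded by loops whose $D_h$-length and Euclidean diameter are arbitrarily small.
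\end{enumerate}
\end{lem}

By lower semicontinuity, the distance between two disjoint compact sets is attained and positive. So two fixed disjoint closed disks are a.s.\ joined by a geodesic. Our last input is~\cite[Theorem 1.10]{dg-compare}.

\begin{lem}[\cite{dg-compare}]\label{lem-bilip}
If $D$ and $\wt D$ are weak LQG metrics with parameter $\xi$, there is a deterministic $\Lambda\ge1$ such that a.s.\ $\Lambda^{-1}D_h\le\wt D_h\le\Lambda D_h$.
\end{lem}

From here to the end of Section~\ref{sec-construction} we fix $D$, $\wt D$, $\Lambda$ and $\zeta\in(0,1)$.

\subsection{Estimates at a single scale}\label{sec-single}

For $z\in\C$ and $r>0$ define the rescaled metrics
\begin{equation}\label{eqn-d}
d(x,y):=\frac{D_h(z+rx,z+ry)}{D_h(\across\A_{2r,3r}(z))},\qquad
\wt d(x,y):=\frac{\wt D_h(z+rx,z+ry)}{D_h(\across\A_{2r,3r}(z))}.
\end{equation}
Thus $d(\across\A_{2,3})=1$. By Axioms III and IV$'$, the law of $(d,\wt d)$ does not depend on $z$. For $0<s'<s\le1$ and $b,\theta>0$, consider the events\footnote{The second event is measurable. A circuit which serves for $x$ also serves for nearby points, and $d(x,\partial B_s(x))$ is lower semicontinuous in $x$. So by compactness the event can be expressed through countably many annuli.}
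\begin{align*}
\ExitEv(s,b)&:=\big\{d(x,\partial B_s(x))>b\ \text{ for all }x\in\ol\A_{4,7}\big\},\\
\LoopEv(s',s,\theta)&:=\big\{d(\around\A_{s',s}(x))<\theta\, d(x,\partial B_s(x))\ \text{ for all }x\in\ol\A_{4,7}\big\}.
\end{align*}
The second event is our substitute for Euclidean continuity of $d$. Estimates of this kind appear in~\cite[Section 3]{dg-confluence} and~\cite[Section 2.4]{pfeffer}; we need only a qualitative version.

\begin{lem}\label{lem-single}
The following hold uniformly in $z\in\C$ and $r>0$.
\begin{enumerate}[(a)]
\item For a fixed annulus $A$, the laws of $d(\around A)$ and $d(\across A)$ are tight on $(0,\infty)$.
\item For fixed $x$, $d(\around\A_{2s,3s}(x))\to0$ in probability as $s\to0$.
\item For fixed $s$, $\PP[\ExitEv(s,b)]\to1$ as $b\to0$.
\item For fixed $s$ and $\theta$, $\PP[\LoopEv(s',s,\theta)]\to1$ as $s'\to0$.
\end{enumerate}
\end{lem}

\begin{proof}
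We may take $z=0$. Part (a) follows from Axiom V$'$. By IV$'$ and V$'$, the variable in (b) is a tight factor times $s^{\xi Q}e^{\xi(h_{sr}(rx)-h_r(0))}$. The difference of circle averages is a centered Gaussian whose variance is $\log s^{-1}+O(1)$ and does not depend on $r$. Since $Q>0$, this gives (b).

For (c), cover $\ol\A_{4,7}$ by finitely many disks $B_{s/4}(y)$. A path from $x\in B_{s/4}(y)$ to $\partial B_s(x)$ crosses $\A_{s/4,s/2}(y)$, so (a) applies.

For (d), use IV$'$ and V$'$ to choose $a_0$ such that, for every annulus of the form $A=\A_{2\rho,3\rho}(y)$, the inequality $d(\around A)\le a_0\,d(\across A)$ has probability at least $p_0$. Apply Lemma~\ref{lem-scales} to the field $h(sr\,\cdot)$ with $R=8/s$. With probability $1-O(s^{-2}2^{-N})$, for every $x\in\ol\A_{4,7}$ the inequality holds for at least $3N/4$ of the annuli
\[
\A_{2sr_k,3sr_k}\big(sz_k(x/s)\big)\subset\A_{sr_k,4sr_k}(x),\qquad k\le N .
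\]
These annuli are disjoint and separate $B_{sr_N}(x)$ from $\partial B_s(x)$. The distances across them therefore sum to at most $d(x,\partial B_s(x))$, whence
\[
d(\around\A_{sr_N,s}(x))\le\frac{4a_0}{3N}\,d(x,\partial B_s(x)).
\]
The left side is finite and the right side is positive. So $\LoopEv(s',s,\theta)$ occurs if $N>4a_0/(3\theta)$ and $s'\le sr_N$.
\end{proof}

\section{The core argument}\label{sec-core}

\subsection{Shortcuts and good radii}\label{sec-good}

\begin{defn}\label{def-shortcut}
Let $P:[0,1]\to\C$ be a $D_h$-geodesic. An interval $(s,t)\subset[0,1]$ is an \emph{$r$-shortcut} if
\[
|P(s)-P(t)|<r\quad\text{and}\quad\wt D_h(P(s),P(t))<(1+\zeta)D_h(P(s),P(t)).
\]
The union of all $r$-shortcuts is denoted by $S_r(P;h)$. We use the same definition for $h$ plus a continuous function.
\end{defn}

Let $f\ge0$ be a smooth function supported in $\A_{4,7}$, let $C>0$, and write $f_{z,r}:=f((\cdot-z)/r)$.

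\begin{defn}\label{def-good}
Given $f$ and $C$, a radius $r>0$ is \emph{good for $(D,\wt D)$} if for each $z\in\C$ there is an event $E_{z,r}$ with the following properties.
\begin{enumerate}[A.]
\item $E_{z,r}$ is determined by $h|_{\A_{r,10r}(z)}$ modulo constants, and $\PP[E_{z,r}]\ge p_0$.
\item On $E_{z,r}$ we have $(h,f_{z,r})_\nabla\ge-C$.
\item A.s.\ on $E_{z,r}$ the following holds. Let $K_1,K_2$ be disjoint compact sets which do not meet $B_{10r}(z)$. If $P$ is a $D_h$-geodesic and $P'$ is a $D_{h-f_{z,r}}$-geodesic from $K_1$ to $K_2$, then
\[
\big|P^{-1}(B_r(z))\big|\le C\,\big|S_r(P';h-f_{z,r})\cap(P')^{-1}(B_{10r}(z))\big| .
\]
\end{enumerate}
\end{defn}

Property C says that time spent near $z$ by the old geodesic is matched, up to a constant, by time spent in shortcuts near $z$ by the new one. The two geodesics need not be close anywhere else. We prove the following in Section~\ref{sec-construction}.

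\begin{prop}\label{prop-good}
There are $f$ and $C$ such that every $r>0$ is good for at least one of the pairs $(D,\wt D)$ and $(\wt D,D)$.
\end{prop}

In the rest of this section we fix such $f$ and $C$ and prove Proposition~\ref{prop-order}. Let $\mathcal K$ be the set of $k\in\N$ for which $r_k$ is good for $(D,\wt D)$. After exchanging $D$ and $\wt D$ if necessary,
\begin{equation}\label{eqn-half}
\#(\mathcal K\cap[1,N])\ge N/2\quad\text{for infinitely many }N .
\end{equation}
We will show that then a.s.\ $\wt D_h\le(1+\zeta)D_h$.

\subsection{An estimate at a typical point of a geodesic}\label{sec-typical}

Fix disjoint closed disks $K_1,K_2$. The pairs $(h,P)$ such that $P\in C([0,1],\C)$ is a $D_h$-geodesic from $K_1$ to $K_2$ form a Borel set. By the Jankov--von Neumann theorem~\cite[Theorem 18.1]{kechris}, we can select such a geodesic $P_h$ as a universally measurable function of $h$. Applying the selection to $h-(h,\psi_0)$, for a fixed $\psi_0\in C_c^\infty(\C)$ of integral one, makes $P_h$ depend only on $h$ modulo constants. The same is then true of
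\[
S_r(h):=S_r(P_h;h)\quad\text{and}\quad S(h):=\bigcap_{k}S_{r_k}(h),
\]
where the intersection is decreasing. The laws of $h$ and $h-f_{z,r}$ modulo constants are equivalent. So for fixed $z$ and $r$, a.s.\ $P_{h-f_{z,r}}$ is a $D_{h-f_{z,r}}$-geodesic from $K_1$ to $K_2$.

Let $U$ be uniform on $[0,1]$ and independent of $h$, and put $X:=P_h(U)$. An \emph{observable} is a function
\[
\phi(h,x)=\Phi\big((h,\psi_1),\dots,(h,\psi_j),x\big),
\]
where the $\psi_i\in C_c^\infty(\C)$ have integral zero, and $\Phi:\R^j\times\C\to[0,1]$ is Lipschitz and vanishes for $x$ outside a compact subset of $\C\setminus(K_1\cup K_2)$.

\begin{lem}\label{lem-moment}
There is a constant $C'$, depending only on $f$ and $C$, such that for every observable $\phi$, as $k\to\infty$ in $\mathcal K$,
\begin{equation}\label{eqn-moment}
\E\big[\phi(h,X)\one_{E_{z_k(X),r_k}}\big]\le C'\,\E\big[\phi(h,X)\one_{\{U\in S_{r_k}(h)\}}\big]+O(r_k).
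\end{equation}
The implicit constant may depend on $\phi$.
\end{lem}

\begin{proof}
Write $r=r_k$. Since $\Phi$ is Lipschitz and $(f_{z,r},\psi_i)=O(r^2)$,
\begin{equation}\label{eqn-lip}
|\phi(h,x)-\phi(h,z)|+|\phi(h,x)-\phi(h-f_{z,r},z)|=O(r)
\end{equation}
uniformly in $h$, $z$ and $x\in B_{10r}(z)$. The Cameron--Martin formula says that for any nonnegative function $F$ of $h$ modulo constants,
\[
\E[F(h)]=\E\big[F(h-f_{z,r})\,e^{(h,f_{z,r})_\nabla-\frac12(f,f)_\nabla}\big].
\]
Here we used the scale invariance of the Dirichlet energy. So property B gives
\begin{equation}\label{eqn-cm}
\E\big[\one_{E_{z,r}}F(h-f_{z,r})\big]\le C_1\E[F(h)],\qquad C_1:=e^{C+\frac12(f,f)_\nabla}.
\end{equation}

Put $m_z(h):=|S_r(h)\cap P_h^{-1}(B_{10r}(z))|$. The sums below run over those $z\in Z_k$ for which $B_{10r}(z)$ misses $K_1\cup K_2$. For large $k$, the point $z_k(X)$ is of this kind whenever $\phi(h,X)\ne0$. Using~\eqref{eqn-lip}, property C and~\eqref{eqn-cm} in turn, we get
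\begin{align*}
\E\big[\phi(h,X)\one_{E_{z_k(X),r}}\big]
&\le\sum_z\E\big[\one_{E_{z,r}}\,\phi(h-f_{z,r},z)\,|P_h^{-1}(B_r(z))|\big]+O(r)\\
&\le C\sum_z\E\big[\one_{E_{z,r}}\,\phi(h-f_{z,r},z)\,m_z(h-f_{z,r})\big]+O(r)\\
&\le CC_1\sum_z\E\big[\phi(h,z)\,m_z(h)\big]+O(r)\\
&=CC_1\,\E\Big[\one_{\{U\in S_r(h)\}}\sum_{z:\,|z-X|<10r}\phi(h,z)\Big]+O(r).
\end{align*}
The last sum has at most $400$ terms, and by~\eqref{eqn-lip} each is $\phi(h,X)+O(r)$. So we can take $C'=400\,CC_1$.
\end{proof}

The constant $C'$ may be very large. What matters is that it does not depend on $\phi$.

\begin{lem}\label{lem-full}
Almost surely, $|S(h)|=1$.
\end{lem}

\begin{proof}
Fix an observable $\phi$, and choose $R\ge1$ so that $\phi$ vanishes for $x\notin B_R$. Apply Lemma~\ref{lem-scales} with $E_k(z)=E_{z,r_k}$ for $k\in\mathcal K$, and with $E_k(z)$ the sure event for $k\notin\mathcal K$. Let $N$ be as in~\eqref{eqn-half}. With probability tending to $1$, every $x\in B_R$ has at least $N/4$ indices $k\in\mathcal K\cap[1,N]$ for which $E_{z_k(x),r_k}$ occurs. Now sum~\eqref{eqn-moment} over $k\in\mathcal K\cap[1,N]$, divide by $N$, and let $N\to\infty$ along the sequence in~\eqref{eqn-half}. Since $S_{r_k}(h)$ decreases to $S(h)$, we obtain
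\begin{equation}\label{eqn-dominate}
\tfrac14\,\E[\phi(h,X)]\le C'\,\E\big[\phi(h,X)\one_{\{U\in S(h)\}}\big].
\end{equation}

We have $U=D_h(K_1,X)/D_h(K_1,K_2)$. Hence the event $\{U\notin S(h)\}$ is determined by $X$ and by $h$ modulo constants, that is, by $X$ and countably many pairings $(h,\psi_i)$ with $\int\psi_i=0$. Moreover, a.s.\ $X\notin K_1\cup K_2$. By martingale convergence and the density of Lipschitz functions, the indicator of this event is therefore an $L^1$ limit of random variables $\phi(h,X)$ with $\phi$ an observable. Passing to the limit in~\eqref{eqn-dominate} gives $\frac14\PP[U\notin S(h)]\le0$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-order} assuming Proposition~\ref{prop-good}}

Let $T:=D_h(K_1,K_2)$. The path $P_h$ is injective and Euclidean continuous, so it is a homeomorphism onto its image. The lengths of $r$-shortcuts therefore tend to $0$ uniformly as $r\to0$. By Lemma~\ref{lem-full}, a.s.\ almost every point of $[0,1]$ lies in arbitrarily short shortcuts.

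By the Vitali covering theorem, for each $\beta>0$ there are finitely many disjoint shortcuts of total length at least $1-\beta$. Use Definition~\ref{def-shortcut} on these intervals and Lemma~\ref{lem-bilip} on the intervals which remain. This gives $\wt D_h(P_h(0),P_h(1))\le(1+\zeta)T+\Lambda\beta T$. Hence a.s.
\[
\wt D_h(K_1,K_2)\le(1+\zeta)D_h(K_1,K_2).
\]
This holds simultaneously for all pairs of disjoint closed disks with rational centers and radii. Given $u\ne v$, take such disks $K_1^j\ni u$ and $K_2^j\ni v$ with radii tending to $0$. By lower semicontinuity,
\[
\wt D_h(u,v)\le\liminf_j\wt D_h(K^j_1,K^j_2)\le(1+\zeta)\liminf_j D_h(K^j_1,K^j_2)\le(1+\zeta)D_h(u,v).
\]
This proves Proposition~\ref{prop-order}. \qed

\section{Constructing the event and the bump function}\label{sec-construction}

It remains to prove Proposition~\ref{prop-good}. We work with the rescaled metrics $d,\wt d$ of~\eqref{eqn-d}. The construction has nine parameters
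\begin{equation}\label{eqn-parameters}
a,\quad\sigma,\quad n,\quad b,\quad\kappa,\quad c,\quad\eta,\quad M,\quad C,
\end{equation}
which will be chosen in this order, one for each condition in the definition of $E_{z,r}$. We put
\[
\delta:=6/n,\qquad\theta:=\min\big\{b/a,\ \zeta/(8\Lambda^2)\big\}.
\]
All parameters are positive, $n$ is an integer, and we require
\[
a>1,\qquad \sigma,c<1,\qquad\delta<\sigma/100,\qquad b<1/2,\qquad\eta<\kappa<\delta/10,\qquad C\ge a/c .
\]

\subsection{Definitions of $f$ and $E_{z,r}$}\label{sec-def}

Let $\Gamma$ be the staircase cycle in the lattice $\delta\Z^2$ whose vertices are
\[
\big\{\delta(i,j):\ |i|+|j|\in\{n,n+1\},\ |i|\le n,\ |j|\le n\big\}.
\]
It has $8n$ edges and Euclidean length $48$. It surrounds $B_4$, and its $3\delta$-neighborhood lies in $\A_{4,7}$. Vertices which are not consecutive are at distance at least $\sqrt2\,\delta$. Among any three consecutive edges, at least one is horizontal. We use a staircase rather than a circle because the axioms do not include rotational invariance.

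For a vertex $v$ of $\Gamma$, and an edge $e$ with midpoint $x_e$, define
\begin{align*}
H_v&:=\ol B_{\delta/2-\kappa}(v), & R_v&:=\{x\in H_v:\eta/2<\operatorname{dist}(x,\partial H_v)<\eta\},\\
W_e&:=B_{2\delta}(x_e), & R_e&:=\A_{2\kappa,3\kappa}(x_e).
\end{align*}
We call the disks $H_v$ \emph{beads}; see Figure~\ref{fig-necklace}. Consecutive beads are at Euclidean distance $2\kappa$, and any other two beads are at distance greater than $\delta/3$. Let $f\ge0$ be a smooth function which is supported in the union of the interiors of the beads and equals $M$ on each annulus $R_v$.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=0.45]
\foreach \ang in {0,90,180,270}{
\begin{scope}[rotate=\ang]
\foreach \m in {0,1,2,3,4}{
\draw[fill=blue!12] ({5-\m},{\m}) circle (0.44);
\draw[fill=blue!12] ({5-\m},{\m+1}) circle (0.44);}
\end{scope}}
\draw (0,0) circle (0.83);
\draw[dashed] (0,0) circle (1.67);
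\draw[dashed] (0,0) circle (2.5);
\node at (0,0) {\small $B_1$};
\draw[fill=blue!12] (11,0) circle (3.2);
\draw[fill=blue!12] (20,0) circle (3.2);
\draw[blue,thick] (11,0) circle (2.95);
\draw[blue,thick] (20,0) circle (2.95);
\node at (11,0) {$H_v$};
\node at (20,0) {$H_w$};
\node[blue] at (11,2.3) {\small $\pi_v$};
\node[blue] at (20,2.3) {\small $\pi_w$};
\draw[very thick] (14.01,1.09) .. controls (15,1.7) and (16,0.6) .. (16.99,1.09);
\draw[very thick,red] (14.01,-1.09) .. controls (15,-0.6) and (16,-1.7) .. (16.99,-1.09);
\foreach \px in {14.01,16.99}{\foreach \py in {1.09,-1.09}{\draw[orange,thick] (\px,\py) circle (0.55);}}
\node at (15.5,2) {\small $P'$};
\node[red] at (15.5,-2) {\small $\gamma$};
\end{tikzpicture}
\caption{\textbf{Left:} the beads, with the annulus $\A_{2,3}$ dashed. \textbf{Right:} the geodesic $P'$ hops across a favorable edge. Six circuits of negligible length connect it to a path $\gamma$ which is nearly optimal for $\wt d$.}\label{fig-necklace}
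\end{figure}

An edge $e=\{v,w\}$ is \emph{favorable} if
\begin{equation}\label{eqn-favorable}
\wt d(H_v,H_w;W_e)\le d(H_v,H_w;W_e).
\end{equation}
Let $E_{z,r}$ be the event that the following conditions hold.
\begin{enumerate}
\item\label{c-around} $d(\around\A_{8,9})<a$.
\item\label{c-loop1} $\LoopEv(\sigma,1,1/a)$ occurs.
\item\label{c-fav} Every arc of $\Gamma$ of Euclidean length at least $\sigma/2$ contains a favorable edge.
\item\label{c-exit1} $\ExitEv(\delta/3,4b)$ occurs.
\item\label{c-edges} $\sum_e d(\around R_e)<b$.
\item\label{c-exit2} $\ExitEv(\kappa,c)$ occurs.
\item\label{c-loop2} $\LoopEv(\eta,\kappa,\theta)$ occurs.
\item\label{c-rims} $e^{-\xi M}\sum_v d(\around R_v)<\theta c$.
\item\label{c-cm} $(h,f_{z,r})_\nabla\ge-C$.
\end{enumerate}
This event is determined by $h|_{\A_{r,10r}(z)}$ modulo constants, and it has property B of Definition~\ref{def-good}. Let $\wt E_{z,r}$ be the event defined in the same way, with the same parameters, after exchanging $D$ and $\wt D$.

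\subsection{Choice of parameters}

\begin{lem}\label{lem-prob}
The parameters can be chosen so that for each $r>0$, either $\PP[E_{z,r}]\ge p_0$ for all $z$, or $\PP[\wt E_{z,r}]\ge p_0$ for all $z$.
\end{lem}

\begin{proof}
Let $\beta:=(1-p_0)/9$. For $j\ne3$, we choose the $j$th parameter in~\eqref{eqn-parameters} so that condition $j$ fails with probability at most $\beta$, for all $z$ and $r$ and for both orderings of the metrics. Condition $j$ then involves only the first $j$ parameters. The choice is possible by Lemma~\ref{lem-single}: use part (a) for conditions~\ref{c-around} and~\ref{c-rims}, part (b) for condition~\ref{c-edges}, part (c) for conditions~\ref{c-exit1} and~\ref{c-exit2}, and part (d) for conditions~\ref{c-loop1} and~\ref{c-loop2}. For condition~\ref{c-cm}, note that $(h,f_{z,r})_\nabla$ is a centered Gaussian of variance $(f,f)_\nabla$.

Condition~\ref{c-fav} involves $\kappa$, so we must choose $n$ in a way which works for every later choice of $\kappa$. Divide $\Gamma$ into $m:=\lceil200/\sigma\rceil$ blocks of equal Euclidean length. Every arc of length at least $\sigma/2$ contains a block. Let $n_*$ be given by Lemma~\ref{lem-disks} with $q=1-\beta/m$. Take $n$ so large that each block contains $n_*$ horizontal edges whose midpoints are pairwise at least $8\delta$ apart. This choice does not involve $\kappa$.

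Now fix all the parameters, and fix $r$. By translation invariance, the probability of~\eqref{eqn-favorable} is the same for all horizontal edges and all $z$. Exchanging $D$ and $\wt D$ reverses the inequality~\eqref{eqn-favorable}. So for one of the two orderings this probability is at least $1/2$. The event~\eqref{eqn-favorable} is determined by $h|_{z+rW_e}$ modulo constants. For that ordering, Lemma~\ref{lem-disks} with $\rho=2\delta r$ and a union bound over the blocks show that condition~\ref{c-fav} fails with probability at most $\beta$.
\end{proof}

\subsection{Forcing a geodesic across a favorable edge}\label{sec-force}

By symmetry, it only remains to check property C for $E_{z,r}$. This step is deterministic. Assume that $E_{z,r}$ occurs, and let $K_1,K_2,P,P'$ be as in property C, viewed in the rescaled coordinates. We may assume that $P$ meets $B_1$, since otherwise there is nothing to prove.

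Let $d'$ and $\wt d'$ be the rescalings of $D_{h-f_{z,r}}$ and $\wt D_{h-f_{z,r}}$, with the same denominator as in~\eqref{eqn-d}. By Weyl scaling and Lemma~\ref{lem-bilip},
\[
d'\le d,\qquad\wt d'\le\wt d,\qquad\wt d'\le\Lambda d' ,
\]
and a path which avoids the interiors of the beads has the same length for $d$ and $d'$. We reparametrize $P:[0,T]\to\C$ by $d$-length and $P':[0,T']\to\C$ by $d'$-length.

Both geodesics start and end outside $B_{10}$. Each therefore meets the circuit given by condition~\ref{c-around} before its first visit to $\ol B_8$ and after its last. Since they are geodesics,
\begin{equation}\label{eqn-time}
\text{for each of $P$ and $P'$, any two times at which it is in $\ol B_8$ differ by less than $a$.}
\end{equation}

By conditions~\ref{c-edges} and~\ref{c-rims}, there are circuits $\pi_e$ in $R_e$ and $\pi_v$ in $R_v$ with
\begin{equation}\label{eqn-circuits}
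\sum_e\len(\pi_e;d')<b,\qquad\sum_v\len(\pi_v;d')<\theta c<b .
\end{equation}
Let $\Pi$ be the union of all these circuits.

\begin{lem}\label{lem-circuits}
\begin{enumerate}[(i)]
\item Any two points of $\Pi$ are at $d'$-distance less than $2b$.
\item Every path from $\ol B_3$ to $\partial B_7$ meets $\Pi$.
\item Let $x\in\partial H_v$ be an endpoint of a path of $d$-length at most $\ell$ which leaves $B_\kappa(x)$. Then there is a circuit $\omega_x$ in $\A_{\eta,\kappa}(x)$ of $d$-length less than $\theta\ell$, and it meets both that path and $\pi_v$.
\end{enumerate}
\end{lem}

\begin{proof}
A connected set which meets both components of the complement of an annulus meets every circuit in the annulus. The circuit $\pi_v$ meets every radius of $H_v$. So for each $x\in\partial H_v$, it contains a point at distance less than $\eta$ from $x$ and a point at distance more than $\delta/2$ from $x$. Together with condition~\ref{c-loop2}, this gives (iii).

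If $v$ is an endpoint of $e$, take $x$ to be the point of $H_v$ nearest to $x_e$. Since $|x-x_e|=\kappa$ and $\eta<\kappa$, we see that $\pi_v$ meets $\pi_e$. Thus $\Pi$ is connected, and (i) follows from~\eqref{eqn-circuits}.

The inner disks of the annuli $R_v$ and $R_e$ cover $\Gamma$. A path as in (ii) meets $\Gamma$, so it crosses one of these annuli. This gives (ii).
\end{proof}

\begin{lem}\label{lem-entry}
We have $T'<T-1$, and $P'$ meets the beads. Let $\tau$ and $\tau'$ be the first and last times at which it does so. Then
\[
|P'(\tau)-P'(\tau')|>\sigma\quad\text{and}\quad\tau'-\tau<4b .
\]
\end{lem}

\begin{proof}
The path $P$ meets $\Pi$ before its first visit to $\ol B_3$ and after its last. In between it crosses $\A_{2,3}$ twice, which takes time at least $2$. Replacing this part of $P$ by a path in $\Pi$ gives $T'\le T-2+2b<T-1$. In particular $P'$ meets the beads, since otherwise its $d$-length would be $T'<T$.

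Let $x:=P'(\tau)$ and $y:=P'(\tau')$. The parts of $P'$ before $\tau$ and after $\tau'$ have the same length for $d$ and $d'$. By~\eqref{eqn-time}, they contain paths of $d$-length less than $a$ from $\partial B_1(x)$ to $x$ and from $y$ to $\partial B_1(y)$. So condition~\ref{c-loop1} gives a circuit in $\A_{\sigma,1}(x)$ of $d$-length less than $1$. If $|x-y|\le\sigma$, then both $P'|_{[0,\tau]}$ and $P'|_{[\tau',T']}$ meet this circuit. That would give $T\le T'+1$, which is false. Hence $|x-y|>\sigma$.

Lemma~\ref{lem-circuits}(iii), applied to the same two paths, gives circuits $\omega_x$ and $\omega_y$ of $d$-length less than $\theta a\le b$. Both meet $\Pi$. The geodesic $P'$ meets $\omega_x$ before time $\tau$ and $\omega_y$ after time $\tau'$. Therefore $\tau'-\tau<b+2b+b$.
\end{proof}

\begin{lem}\label{lem-hop}
There are an edge $e=\{v,w\}$ and times $s<t$ with $P'(s)\in\partial H_v$ and $P'(t)\in\partial H_w$ such that $P'([s,t])\subset B_{\delta/3}(P'(s))$ and
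\[
t-s=\len(P'|_{[s,t]};d)\ge\wt d(H_v,H_w).
\]
\end{lem}

\begin{proof}
A \emph{hop} is an interval $[s,t]\subset[\tau,\tau']$, with $s<t$, such that $P'$ is in a bead at times $s$ and $t$ but at no time in between. During a hop, $P'$ has $d$-length $t-s<4b$. By condition~\ref{c-exit1}, it stays in $B_{\delta/3}(P'(s))$. So a hop either returns to the same bead or moves to a neighboring one.

By uniform continuity, only finitely many hops change the bead. The beads visited by $P'$ therefore form a nearest-neighbor walk on $\Gamma$. By Lemma~\ref{lem-entry}, its first and last vertices are more than $\sigma-\delta>\sigma/2$ apart. A walk between two vertices of a cycle traverses every edge of one of the two arcs between them. So by condition~\ref{c-fav}, some hop $[s,t]$ traverses a favorable edge $e=\{v,w\}$. Since $P'([s,t])\subset B_{\delta/3}(P'(s))\subset W_e$,
\[
t-s\ge d(H_v,H_w;W_e)\ge\wt d(H_v,H_w;W_e)\ge\wt d(H_v,H_w).\qedhere
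\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop-good}}

Take $v,w,s,t$ from Lemma~\ref{lem-hop} and put $\ell:=t-s$. The two beads are $2\kappa$ apart, so $\ell>c$ by condition~\ref{c-exit2}. Choose a path $\gamma$ from $\partial H_v$ to $\partial H_w$ of $\wt d$-length at most $(1+\theta)\ell$. Its $d$-length is at most $2\Lambda\ell$.

Apply Lemma~\ref{lem-circuits}(iii) at both ends of $P'|_{[s,t]}$ and at both ends of $\gamma$. We obtain four circuits which, together with $\pi_v$ and $\pi_w$, connect $P'$ to $\gamma$ on both sides of the gap, as in Figure~\ref{fig-necklace}. By~\eqref{eqn-circuits}, these six circuits have total $d'$-length at most
\[
2\theta\ell+4\Lambda\theta\ell+\theta c\le7\Lambda\theta\ell .
\]
Since $P'$ starts and ends outside $B_{10}$, it meets $\omega_{P'(s)}$ at some time $s'<s$ and $\omega_{P'(t)}$ at some time $t'>t$. Following the circuits and $\gamma$, we find
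\[
\wt d'(P'(s'),P'(t'))\le(1+\theta)\ell+7\Lambda^2\theta\ell\le(1+\zeta)\ell<(1+\zeta)(t'-s').
\]
Also $|P'(s')-P'(t')|<\delta/3+2\kappa<1$. In the original coordinates and parametrization, $(s',t')$ is therefore an $r$-shortcut for $P'$. It contains $[s,t]$, during which $P'$ stays in $B_{10r}(z)$. So by~\eqref{eqn-time} and the bound $T'<T$,
\[
\big|P^{-1}(B_r(z))\big|\le\frac aT\le\frac ac\cdot\frac{\ell}{T'}\le C\,\big|S_r(P';h-f_{z,r})\cap(P')^{-1}(B_{10r}(z))\big| .
\]
This is property C. Together with Lemma~\ref{lem-prob}, it proves Proposition~\ref{prop-good}, and hence Theorem~\ref{thm-weak}. \qed

\section{Normalization of the subsequential limits}\label{sec-median}

\begin{proof}[Proof of Lemma~\ref{lem-median}]
For an interval $I$, a \emph{crossing} of $[0,1]\times I$ is a path in this set joining its two vertical sides. Let $L(I)$ be the infimal $D_h$-length of such a crossing, so that $L=L([0,1])\in(0,\infty)$ a.s.
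\medskip

\noindent\textit{Step 1: a.s.\ $L([0,1])=L((0,1))$.}
The probability that $L([y,y+1])=L((y,y+1))$ does not depend on $y$. By Fubini's theorem, it suffices to show that a.s.\ this equality holds for all but countably many $y$. A \emph{terminal} is a point of $\mathbb Q^2$ or one of the lines $\{0\}\times\R$ and $\{1\}\times\R$. For terminals $p,p'$ and rational $q$, the $[0,\infty]$-valued functions
\[
t\mapsto D_h(p,p';[0,1]\times[q,t])\quad\text{and}\quad t\mapsto D_h(p,p';[0,1]\times[t,q])
\]
are monotone. So we may assume that none of them jumps at $y$ or at $y+1$.

Take a crossing of $[0,1]\times[y,y+1]$ of finite length which meets the vertical sides only at its endpoints. Cut it at finitely many points of height $y+1/2$ into pieces, none of which meets both horizontal sides. By Lemma~\ref{lem-basic}(a) and (c), each cut point can be joined to a rational point by an arbitrarily short path in the open square. So at arbitrarily small cost we may assume that each piece runs between terminals.

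A piece which avoids the bottom side lies in $[0,1]\times[q,y+1]$ for some rational $q\in(y,y+1)$. As there is no jump at $y+1$, it can be replaced at arbitrarily small cost by a path between the same terminals in $[0,1]\times[q,t]$, for some $t<y+1$. Pieces which avoid the top side are treated in the same way. The result is a crossing of $[0,1]\times(y,y+1)$.
\medskip

\noindent\textit{Step 2: convergence of the crossing lengths.}
Write $D^n:=\mathfrak a_{\ep_n}^{-1}D^{\ep_n}$, and let $L_n$ be $\mathfrak a_{\ep_n}^{-1}$ times the infimal LFPP length of a crossing of $[0,1]^2$. For rational $q\in(0,1/2)$ and integers $M\ge0$, put
\[
G_q:=[-1,2]\times[q,1-q],\qquad g_{q,M}:=M\min\{1,\operatorname{dist}(\cdot,G_q)\}.
\]
Passing to a subsequence, we may assume that a.s.\ $D^n_{h+g}\to D_{h+g}$ for every $g=g_{q,M}$. We claim that a.s.\ $L_n\to L$.

Suppose that $L_n\to\ell<\infty$ along some subsequence. Take nearly optimal crossings $\gamma_n:[0,1]\to[0,1]^2$ at constant LFPP speed. By Tychonoff's theorem they have a cluster point $\gamma$ for pointwise convergence. By~\eqref{eqn-liminf}, $D_h(\gamma(s),\gamma(t))\le\ell|t-s|$ for all $s,t$. So $\gamma$ is a crossing of length at most $\ell$. Hence $\liminf L_n\ge L$.

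Conversely, let $\ell>L$. By Step 1 there is a crossing of $[0,1]\times(0,1)$ of length less than $\ell$. Using the loops of Lemma~\ref{lem-basic}(c) around its endpoints, we get a path of length less than $\ell$ in some $G_q$, from a point $u$ with $\operatorname{Re}u<0$ to a point $v$ with $\operatorname{Re}v>1$. Let $O\subset\R\times(0,1)$ be the open $q$-neighborhood of $G_q$. By Weyl scaling, $g=g_{q,M}$ satisfies
\[
D_{h+g}(u,v)<\ell<D_{h+g}(u,\partial O)
\]
when $M$ is large. By~\eqref{eqn-recovery}, for large $n$ there are paths of $D^n_{h+g}$-length less than $\ell$ whose endpoints converge to $u$ and $v$. By~\eqref{eqn-liminf}, they eventually stay in $O$, so they contain crossings of $[0,1]^2$. Since $g\ge0$, this gives $\limsup L_n\le\ell$, and the claim follows.
\medskip

\noindent\textit{Step 3: the median.}
Since $1$ is a median of each $L_n$, it is a median of $L$. Let $g\in C_c^\infty(\C)$ equal $1$ near $[0,1]^2$ and have average zero on the unit circle. For $t\in\R$, the laws of $h$ and $h+tg$ are equivalent, and adding $tg$ to $h$ multiplies $L$ by $e^{\xi t}$. So the support of the law of $\log L$ is invariant under all translations, and is therefore $\R$. In particular, $L$ has only one median.
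\end{proof}

\end{document}
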